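\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prb*}{Problem}

\newcommand{\X}{\mathfrak{X}}
\newcommand{\Li}{\mathscr{L}_\infty}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\allowdisplaybreaks

\begin{document}

\title[An $\Li$-saturated space with very few operators]{An $\Li$-saturated Banach space with the scalar-plus-compact property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B03, 46B06, 46B25, 46B45}

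\begin{abstract}
We construct a Banach space that does not contain $c_0$ and in which every infinite dimensional closed subspace contains an infinite dimensional $\Li$-space. This gives a negative answer to a problem attributed to H. P. Rosenthal. The space is hereditarily indecomposable and all of its $\Li$-subspaces have the scalar-plus-compact property. In particular, there is a hereditarily indecomposable $\Li$-space with the scalar-plus-compact property, every subspace of which contains another such space.
\end{abstract}

\maketitle

\section*{Introduction}

Throughout the paper Banach spaces are real and, unless stated otherwise, subspaces are closed and infinite dimensional. A space is an $\mathscr{L}_{\infty,\lambda}$-space if each of its finite dimensional subspaces lies in one that is $\lambda$-isomorphic to some $\ell_\infty^n$, and an $\Li$-space if this holds for some $\lambda$. J. Bourgain and F. Delbaen \cite{BD} discovered that such a space need not contain $c_0$. Their method was later used by S. A. Argyros and R. Haydon \cite{AH} to obtain a hereditarily indecomposable (HI) $\Li$-space with the scalar-plus-compact property, that is, one on which every operator is a compact perturbation of a multiple of the identity. These examples contain reflexive subspaces or $\ell_1$, so their $\Li$ structure is entirely lost in suitable subspaces.

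S. A. Argyros and P. Motakis \cite{AM} answered a question of Bourgain \cite{B} by constructing an HI $\Li$-space $\X_{\mathfrak{nr}}$ with the scalar-plus-compact property and without reflexive subspaces. They also showed that its skipped block subspaces contain no $\Li$-space. Call a space \emph{$\Li$-saturated} if every subspace contains an $\Li$-subspace. The following question, which they attribute to H. P. Rosenthal, was left open in \cite{AM}.

\begin{prb*}
Must an $\Li$-saturated Banach space contain a copy of $c_0$?
\end{prb*}

It is suggested in \cite{AM} that a counterexample would probably be saturated with spaces having the scalar-plus-compact property. We show that a counterexample exists and that it can be chosen with this feature.

\begin{thm*}
There is a Banach space $\X$ with a shrinking basis that has the following properties.
\begin{itemize}
\item[(i)] Every subspace of $\X$ contains an $\mathscr{L}_{\infty,2000}$-subspace.
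\item[(ii)] If $Y$ is a subspace of $\X$, every operator $T:Y\to\X$ has the form $\lambda I_Y+S$, where $I_Y$ is the inclusion and $S$ is strictly singular. In particular, $\X$ is HI and does not contain $c_0$.
\item[(iii)] If moreover $Y$ has the Dunford-Pettis property, for instance if $Y$ is an $\Li$-space, then $S$ is compact.
\end{itemize}
\end{thm*}

Passing to an $\Li$-subspace of $\X$ strengthens the main theorem of \cite{AM}.

\begin{cor*}
There is an $\Li$-saturated HI space $\mathfrak{Z}$, which is itself an $\Li$-space with $\mathfrak{Z}^*\simeq\ell_1$, such that $\mathfrak{Z}$ and all of its $\Li$-subspaces have the scalar-plus-compact property. It contains no copy of $c_0$ or $\ell_1$, no reflexive subspace and no boundedly complete basic sequence.
\end{cor*}

The Bourgain-Delbaen method has been developed in several other directions. These include an unconditionally saturated space with the scalar-plus-compact property \cite{MPS} and spaces with prescribed Calkin algebras \cite{M,LiuShen}. T. Kania and N. J. Laustsen \cite{KL} proved the conclusion of (iii) for a particular $\Li$-subspace of the Argyros-Haydon space, and \cite{AM} extends this to the subspaces associated with self-determined sets. We are not aware of an earlier space in which every subspace contains a subspace with the scalar-plus-compact property.

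Let us describe the difficulty and the way around it. To exclude $c_0$ one usually norms a space with functionals $\frac1m(b_1+\cdots+b_n)$, where $n$ is much larger than $m$. On a subspace whose dual is $\ell_1$ these cannot be uniformly bounded, unless correction terms are added. In a Bourgain-Delbaen space the corrections are coordinate functionals. They vanish on suitably skipped subspaces, and this is the reason why $\X_{\mathfrak{nr}}$ is not $\Li$-saturated. In a saturated space the $\Li$-subspaces are nested to any depth. Each one needs its own corrections, and those made for one subspace disturb the others.

We therefore define $\X$ by a norming set $W$, together with a tree whose branches carry Bourgain-Delbaen structures. Every $g\in W$ has a \emph{trace}, which predicts, for each branch, the $\ell_1$ coordinates of the restriction of $g$ to a subspace modelled on that branch. Each functional comes with a finite family of correctors that act on all branches simultaneously. The main estimate, Proposition \ref{trace}, says that the corrections outweigh the disturbances they cause, so that all traces are uniformly bounded. Because the families of correctors are finite, a random choice of signs produces, in any subspace, vectors on which all of them almost vanish. On such vectors the prediction is accurate.

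Several ingredients come from earlier work. The triangular system \eqref{dstar} is that of \cite{BD}, and indexing its coordinates by the functionals that have to be accommodated follows \cite{AH,FOS}. Weights, coding, rapidly increasing sequences and dependent sequences go back to \cite{MR,S,GM}. Tying the weight of a functional to its position is a form of saturation under constraints \cite{OS}, and the use of an ill-founded coding tree to shape every subspace is taken from \cite{AMdual,AM}. Testing operators on rapidly increasing sequences follows \cite{AH}, and the use of $\ell_1$-sequences in the dual to prove compactness follows \cite{AM}. The traces and the simultaneous correction scheme appear to be new.

The hypothesis on $Y$ in (iii) cannot be dropped (Remark \ref{sharp}). We have not optimized the constant in (i), and we leave the following question open.

\begin{prb*}
Given $\lambda>1$, is there a Banach space not containing $c_0$ in which every subspace contains an $\mathscr{L}_{\infty,\lambda}$-subspace?
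\end{prb*}

\section{The definition of the space $\X$}

In this section we define the norming set and prove that the traces are bounded. All objects are produced by one recursion. We describe them first and give the order of their construction in Subsection \ref{recursion}. Intervals are intervals of integers. The space $c_{00}=c_{00}(\N)$, with unit vectors $(e_q)_{q\geqslant1}$, acts on itself by the usual inner product.

\subsection{The tree, the labels and the traces}
We shall define integers $m_p$, $n_p$ for $p\geqslant0$, finite sets $\Lambda_0\subset\Lambda_1\subset\cdots$ of \emph{labels}, and a set $\T$ of even non-negative integers, the \emph{nodes}. We have $0\in\T$, and every other node $\tau$ has a predecessor $\tau^-\in\T$ with $\tau^-<\tau$. This makes $\T$ a tree, whose order we denote by $\preceq$. Some nodes are called \emph{junctions}, and $0$ is one of them. For $\tau\neq0$ let $t(\tau)$ be the last junction strictly below $\tau$. Then $\tau$ is a junction precisely when it lies $n_{t(\tau)}$ steps above $t(\tau)$.

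Write $\tau|p$ for the largest node $\sigma\preceq\tau$ with $\sigma\leqslant p$. A function $\varphi$ on $\T$ is \emph{$p$-determined} if $\varphi(\tau)=\varphi(\tau|p)$ for all $\tau$. We denote by $\F_p$ the finite set of $p$-determined functions $F:\T\to\Lambda_p$ and call them \emph{rules}. Note that $\F_p\subset\F_{p+1}$ and $\#\Lambda_p\leqslant\#\F_p$.

Let $\Gamma=\{(t,V):t\text{ is a junction},\ V\in\Lambda_t\}$. We equip $c_{00}(\Gamma)$ with the $\ell_1$ norm $\|\cdot\|_1$ and denote its unit vectors by $e^*_{t,V}$. Each label $V\in\Lambda_p$ will carry a $p$-determined function $R_V:\T\to c_{00}(\Gamma)$ such that $R_V(\tau)$ only involves coordinates $(t,V')$ with $t\prec\tau$. Put
\begin{equation}\label{dstar}
d^*_{t,V}=e^*_{t,V}-10R_V(t).
\end{equation}
This system is triangular. Hence $(d^*_\gamma)_{\gamma\in\Gamma}$ is an algebraic basis of $c_{00}(\Gamma)$, and for every node $\tau$ the vectors $d^*_{t,V}$ with $t\prec\tau$ have the same span as the corresponding $e^*_{t,V}$. Let $(d_\gamma)_{\gamma\in\Gamma}$ be the linear forms biorthogonal to $(d^*_\gamma)_{\gamma\in\Gamma}$.

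For a scalar or vector valued function $\varphi$ on $\T$ set $\partial\varphi(\sigma)=\varphi(\sigma)-\varphi(\sigma^-)$. We say that $\varphi$ \emph{lives on} $(p,q]$ if $\varphi(0)=0$ and $\partial\varphi(\sigma)=0$ unless $p\leqslant t(\sigma)<\sigma\leqslant q$. Such a function is $q$-determined. If $A\subset\T$ and $\one_A$ is $p$-determined, then $\one_A\varphi$ also lives on $(p,q]$ and $\partial(\one_A\varphi)=\one_A\partial\varphi$.

\begin{dfn}
A \emph{capacity} on $(p,q]$ is a function $\omega:\T\to\R$ that lives on $(p,q]$ and satisfies $\partial\omega\geqslant0$. A \emph{trace} on $(p,q]$ is a function $\varphi:\T\to c_{00}(\Gamma)$ that lives on $(p,q]$ and such that each $\partial\varphi(\sigma)$ is in the span of $\{d^*_{t(\sigma),V}:V\in\Lambda_{t(\sigma)}\}$.
\end{dfn}

For a capacity $\omega$ on $(p,q]$ and $F\in\F_p$ define
\[
O(\omega,F)(\tau)=\sum_{0\prec\sigma\preceq\tau}\partial\omega(\sigma)\,d^*_{t(\sigma),F(\tau)},
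\]
where terms with $\partial\omega(\sigma)=0$ are omitted. In the remaining terms $t(\sigma)\geqslant p$, so that $F(\tau)\in\Lambda_{t(\sigma)}$ and $\tau|p=\sigma|p=t(\sigma)|p$. It follows that $O(\omega,F)$ is a trace on $(p,q]$ and that $R_{F(\tau)}(t(\sigma))=R_{F(\tau)}(\tau)$. By \eqref{dstar},
\begin{equation}\label{reset}
\big\|O(\omega,F)(\tau)+10\,\omega(\tau)R_{F(\tau)}(\tau)\big\|_1\leqslant\omega(\tau).
\end{equation}
The trace $O(\omega,F)$ is additive and positively homogeneous in $\omega$, and its value at $\tau$ depends on $F$ only through $F(\tau)$. Also, $O(\one_A\omega,F)=\one_AO(\omega,F)$ when $\one_A$ is $p$-determined.

\subsection{Frames and their functionals}
The norming functionals are organized in \emph{frames}. A frame $P$ has an interval $(p,q]$, with \emph{start} $p$ and \emph{end} $q$, a \emph{weight}, and a capacity $\omega_P$ on $(p,q]$. It also has a finite set $D_P$ of functionals in $c_{00}$ supported in $(p,q]$. Every $g\in D_P$ comes with two traces on $(p,q]$, namely \emph{its trace} $\hat g$ and its \emph{residue} $R_g$. For each $F\in\F_p$ there is a distinguished element $h_{P,F}\in D_P$, called a \emph{corrector}. Functionals that arise from different data are regarded as different. The weight, start and end of a functional are those of its frame.

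There are three kinds of frames.
\begin{itemize}
\item[(a)] For $q\geqslant1$ there is a \emph{simple} frame with interval $(q-1,q]$ and weight $\infty$. Here $D_P=\{0,e_q\}$, and the correctors, the capacity, the traces and the residues are all zero.
\item[(b)] Let $p$ be odd and $1\leqslant a\leqslant n_p$. Let $P_1,\dots,P_a$ be frames with intervals $(p_s,q_s]$ such that $p<p_1$ and $q_s<p_{s+1}$. They are the \emph{children} of a \emph{free} frame with interval $(p,q_a+1]$ and weight $p$.
\end{itemize}
A \emph{move} is a triple $(\sigma,P,(f_V)_{V\in\Lambda_t})$, where $\sigma$ is a node, $t$ is the last junction with $t\preceq\sigma$, $P$ is a free frame with start $\sigma+1$, and $f_V\in D_P$. To every node $\tau\neq0$ we shall attach a move $(\tau^-,P^\tau,(f^\tau_V)_V)$ such that $P^\tau$ ends before $\tau$.
\begin{itemize}
\item[(c)] Let $\tau\neq0$ be a node, $p=t(\tau)$, and let $p=\tau_0\prec\tau_1\prec\cdots\prec\tau_a=\tau$ be the path from $p$ to $\tau$. The \emph{coded} frame of $\tau$ has children $P_s=P^{\tau_s}$, $1\leqslant s\leqslant a$, interval $(p,\tau+1]$ and weight $p$.
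\end{itemize}

Let $P$ be a free or coded frame with start $p$ and children $P_1,\dots,P_a$. Divide $\{1,\dots,a\}$ into consecutive \emph{groups} of $m_p/20$ indices, the last of which may be shorter. Let $G=(a',a]$ be the last group, and let $P'$ be the frame of the same kind with start $p$ and children $P_1,\dots,P_{a'}$. Its end is at most the start $p'$ of $P_{a'+1}$. If $a'=0$, everything associated with $P'$ is understood to be zero. Set
\[
A=\{\tau:\omega_{P'}(\tau)<1/2\},\qquad \kappa=\frac1{m_p}\sum_{s\in G}\omega_{P_s}.
\]
Let $\nu=0$ if $P$ is free, and $\nu(\tau)=\frac1{n_p}\#\{s\in G:\tau_s\preceq\tau\}$ if $P$ is coded. Since $\one_A$ is $p'$-determined, we obtain a capacity by putting
\begin{equation}\label{capacity}
\omega_P=\omega_{P'}+\one_A\kappa+\nu .
\end{equation}

An element $g\in D_P$ is specified by a rule $F\in\F_p$ and \emph{inputs} $b_1,\dots,b_a$.
\begin{itemize}
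\item If $P$ is free, each $b_s$ is an arbitrary element of $\{0\}\cup\pm\frac1{24}D_{P_s}$. The corrector $h_{P,F}$ is the element with rule $F$ and zero inputs.
\item If $P$ is coded, we require $b_s=\theta_pf^{\tau_s}_{F(p)}$, where $\theta_p=2^{-p-7}$. The resulting element is $h_{P,F}$.
\end{itemize}
Each input is a multiple of an element of $D_{P_s}$, and $\hat b_s$ denotes the same multiple of the trace of that element. Let $g'\in D_{P'}$ be specified by $F$ and $b_1,\dots,b_{a'}$. We shall have $g'\in\Lambda_{p'}$ when $a'>0$. Define $F'\in\F_{p'}$ by
\[
F'(\tau)=F(\tau)\ \text{ for }\tau\in A,\qquad F'(\tau)=g'\ \text{ for }\tau\notin A,
\]
and put $h_s=h_{P_s,F'}$ for $s\in G$. Finally, define
\begin{equation}\label{functional}
\begin{gathered}
g=g'+\frac1{m_p}\sum_{s\in G}(h_s+b_s),\qquad
\hat g=\hat g'+\frac1{m_p}\sum_{s\in G}(\hat h_s+\hat b_s)+O(\nu,F),\\
R_g=\hat g-O(\omega_P,F).
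\end{gathered}
\end{equation}
Informally, on each branch the correctors of the children follow the rule $F$ until the capacity reaches $1/2$. After that they are used to damp the residue.

Unfolding \eqref{functional} over all groups gives
\begin{equation}\label{unfold}
g=\frac1{m_p}\sum_{s=1}^a(h_s+b_s),\qquad
\hat g=\frac1{m_p}\sum_{s=1}^a(\hat h_s+\hat b_s)+\nu_P\,d^*_{p,F(p)}.
\end{equation}
Here $\nu_P(\tau)=\frac1{n_p}\#\{s\leqslant a:\tau_s\preceq\tau\}$ if $P$ is coded, and the last term is absent if $P$ is free. Each $h_s$ is a corrector of $P_s$. For fixed $P$, it depends only on $F$ and on the inputs in the groups preceding that of $s$. In particular, the partial sums of the first expression in \eqref{unfold} are again functionals of frames.

\subsection{The recursion}\label{recursion}
We keep a finite queue of moves, which is initially empty. At stage $q=0,1,2,\dots$ we do the following.
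\begin{itemize}
\item[(1)] If $q>0$ is even and the queue is not empty, we make $q$ a node, attach to it the first move in the queue, and send that move to the back. This determines $q^-$ and whether $q$ is a junction.
\item[(2)] We form the finitely many frames with end $q$, together with their capacities and functionals. This only uses objects from earlier stages. We append to the queue the finitely many moves whose frame has end $q$.
\item[(3)] We let $\Lambda_q$ consist of a label $\mathbf 0$, with $R_{\mathbf 0}=0$, and of all functionals of free or coded frames with end at most $q$. The function carried by such a label is its residue. This determines $\F_q$ and, if $q$ is a junction, the vectors $d^*_{q,V}$.
\item[(4)] With $n_{-1}=1$, we choose $m_q$ to be a multiple of $20$ and define $n_q$ so that
\begin{equation}\label{parameters}
m_q\geqslant4^{q+20}\,n_{q-1}^2\,\#\F_q,\qquad n_q=m_q^{q+6}.
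\end{equation}
\end{itemize}
Every function on $\T$ introduced at stage $q$ is $q$-determined. It is specified on the nodes that exist at that stage and is extended to later nodes accordingly. The queue guarantees that \emph{every move is attached to infinitely many nodes}.

\begin{prp}\label{trace}
For every frame $P$, every $g\in D_P$ and every node $\tau$,
\[
\omega_P(\tau)\leqslant2,\qquad \|R_g(\tau)\|_1\leqslant\min\{\omega_P(\tau),1\},\qquad \|\hat g(\tau)\|_1\leqslant12\,\omega_P(\tau).
\]
In particular, $\|\hat g(\tau)\|_1\leqslant24$, and $\|d^*_\gamma\|_1\leqslant11$ for all $\gamma\in\Gamma$.
\end{prp}

\begin{proof}
Put $\beta_p=\frac14+12\sum_{i\geqslant p}\theta_i$, so that $\frac14\leqslant\beta_p\leqslant\frac12$. We use induction on the end of $P$, and we prove in addition that the correctors of a frame with start $p$ satisfy $\|R_g(\tau)\|_1\leqslant\beta_p\min\{\omega_P(\tau),1\}$. Simple frames are trivial, so we adopt the notation of \eqref{capacity} and \eqref{functional}.

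By the inductive hypothesis $\kappa\leqslant1/10$. Summed over all groups, the terms $\nu$ in \eqref{capacity} contribute at most $1$. The terms $\one_A\kappa$ contribute at most $\frac12+\frac1{10}$, because they are only added while the capacity is below $1/2$. Thus $\omega_P\leqslant2$.

Let $\beta=\beta_p$ if $g$ is a corrector and $\beta=1$ otherwise. The children start after $p$, so $\|R_{h_s}(\tau)\|_1\leqslant\beta_{p+1}\omega_{P_s}(\tau)$. If $g$ is a corrector, then $\|\hat b_s(\tau)\|_1\leqslant12\theta_p\omega_{P_s}(\tau)$. In general $\|\hat b_s(\tau)\|_1\leqslant\frac12\omega_{P_s}(\tau)$. In both cases
\[
\Delta=\frac1{m_p}\sum_{s\in G}(R_{h_s}+\hat b_s)\quad\text{satisfies}\quad\|\Delta(\tau)\|_1\leqslant\beta\kappa(\tau).
\]
Now $\hat h_s=R_{h_s}+O(\omega_{P_s},F')$, and $F'=F$ on $A$. Hence \eqref{capacity} and \eqref{functional} give
\[
R_g=R_{g'}+\Delta+O(\kappa,F')-O(\one_A\kappa,F)=R_{g'}+\Delta+\one_{\T\setminus A}\,O(\kappa,F').
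\]
Fix $\tau$ and put $\rho=\min\{\omega_{P'}(\tau),1\}$. If $g$ is a corrector and $a'>0$, then $g'$ is a corrector too. So in all cases $\|R_{g'}(\tau)\|_1\leqslant\beta\rho$.

If $\tau\in A$, then $\|R_g(\tau)\|_1\leqslant\beta(\rho+\kappa(\tau))$, and $\rho+\kappa(\tau)\leqslant\min\{\omega_P(\tau),1\}$.

If $\tau\notin A$, then $\rho\geqslant1/2$ and $F'(\tau)=g'$. By \eqref{reset} and $10\kappa\leqslant1$,
\[
\|R_g(\tau)\|_1\leqslant(1-10\kappa(\tau))\beta\rho+\beta\kappa(\tau)+\kappa(\tau)\leqslant\beta\rho,
\]
because $10\beta\rho\geqslant5\beta\geqslant\beta+1$. This proves the estimates for the residue.

The vectors $d^*_{t,V}$ occurring in $O(\omega_P,F)$ have $t$ smaller than the end of $P$. By \eqref{dstar} and the inductive hypothesis they have norm at most $11$. Therefore $\|\hat g(\tau)\|_1\leqslant11\omega_P(\tau)+\|R_g(\tau)\|_1\leqslant12\omega_P(\tau)$.
\end{proof}

\subsection{The space $\X$}
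Let $W$ be the union of all the sets $D_P$. By \eqref{unfold} and induction, the coordinates of every $g\in W$ have modulus at most $1$. We define $\X$ to be the completion of $c_{00}$ under the norm
\[
\|x\|=\sup\{|g(x)|:g\in W\}.
\]
For finite $w$ we also set $|x|_w=\sup\{|g(x)|:g\in W\text{ has weight }w\}$, with $\sup\varnothing=0$.

Let $g$ be as in \eqref{unfold}. Its restriction to an initial interval of $\N$ is a partial sum in \eqref{unfold} plus the restriction of at most one term $(h_s+b_s)/m_p$. By induction this restriction has norm at most $1+4/m_p\leqslant2$. Hence $(e_q)_q$ is a normalized Schauder basis of $\X$ with basis constant at most $2$.

\section{Rapidly increasing sequences and exact vectors}

In this section we prove lower and upper estimates for block sequences, and we show that every subspace contains a rapidly increasing sequence. The traces play no role here.

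\subsection{Lower estimates}
A sequence in $\pm W$ is \emph{escaping} if the starts of its terms tend to infinity. Such a sequence is weak$^*$ null.

\begin{lem}\label{escape}
Every seminormalized and coordinatewise null sequence in $\X$ has a subsequence $(x_k)_k$ for which there is an escaping sequence $(b_k)_k$ with $\inf_kb_k(x_k)>0$.
\end{lem}

\begin{proof}
After a perturbation we may assume that $(x_k)_k$ is a block sequence. Choose $g_k\in W$ with $|g_k(x_k)|\geqslant\|x_k\|/2$. If their starts are unbounded, we are done. Otherwise we may assume that they all have the same finite weight $p$.

Let $r_k=\min\supp x_k$ and expand $g_k$ by \eqref{unfold}. Children that end before $r_k$ do not act on $x_k$. Of the others, at most one starts before $r_k-1$, and it contributes at most $2\|x_k\|/m_p\leqslant\|x_k\|/4$. Hence some functional with start at least $r_k-1$ takes on $x_k$ a value of modulus at least $m_p\|x_k\|/(8n_p)$.
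\end{proof}

Let $P$ be a free frame with start $p$ and children $P_1,\dots,P_n$, and let $b_l\in\pm D_{P_l}$. For $\ep\in\{-1,1\}^n$ we denote by $f^\ep$ the element of $D_P$ with constant rule $\mathbf 0$ and inputs $\ep_lb_l/24$. Thus
\begin{equation}\label{feps}
f^\ep=\frac1{m_p}\sum_{l=1}^n\Big(h_l^\ep+\frac{\ep_l}{24}b_l\Big),
\end{equation}
where $h^\ep_l\in D_{P_l}$ depends only on the signs in the groups preceding that of $l$.

\begin{lem}\label{lower}
In this situation, let $G_1<\cdots<G_N$ be a partition of $\{1,\dots,n\}$ into intervals, each contained in a single group. Suppose that $v_r\in c_{00}$ vanishes on the interval of $P_l$ whenever $l\notin G_r$. Then there are signs $\delta_1,\dots,\delta_N$ with
\[
\Big\|\sum_{r=1}^N\delta_rv_r\Big\|\geqslant\frac1{24m_p}\sum_{r=1}^N\sum_{l\in G_r}b_l(v_r).
\]
\end{lem}

\begin{proof}
Take independent uniform signs $\delta_r$ and put $\ep_l=\delta_r$ for $l\in G_r$. For such $l$, the functional $h^\ep_l$ is independent of $\delta_r$. By \eqref{feps}, the right-hand side is the expectation of $f^\ep(\sum_r\delta_rv_r)$.
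\end{proof}

Let $(x_k)_k$ be a block sequence and $(b_k)_k$ an escaping sequence with $b_k(x_k)\geqslant c>0$. Apply the lemma to sufficiently separated terms, with the $G_r$ singletons. For every odd $p$ we find arbitrarily late indices $k_1<\cdots<k_{n_p}$ and signs such that
\begin{equation}\label{lowerest}
\Big\|\sum_{l=1}^{n_p}\pm x_{k_l}\Big\|\geqslant\frac{c\,n_p}{24\,m_p}.
\end{equation}
Together with Lemma \ref{escape}, this already shows that $\X$ does not contain $c_0$.

\subsection{Rapidly increasing sequences}

\begin{dfn}
A bounded and coordinatewise null sequence $(u_k)_k$ in $\X$ is a \emph{rapidly increasing sequence} (RIS) if $\sup_w\limsup_km_w|u_k|_w<\infty$. It is \emph{small} if $\limsup_k\|u_k\|<1$ and $\limsup_km_w|u_k|_w<1$ for every $w$.
\end{dfn}

Subsequences and norm-null perturbations of a RIS are again RIS, and every RIS has a non-zero multiple that is small.

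\begin{lem}\label{average}
Let $u=\frac1N(v_1+\cdots+v_N)$, where the $v_i$ are successive vectors of norm at most one. Then $|u|_w\leqslant4/m_w$ whenever $n_w\leqslant N$.
\end{lem}

\begin{proof}
Let $g$ have weight $w$. There are at most $N+n_w$ pairs $(s,i)$ such that the interval of the $s$-th child meets the support of $v_i$. By \eqref{unfold}, each pair contributes at most $2/(Nm_w)$ to $|g(u)|$.
\end{proof}

\begin{prp}\label{RIS}
Every subspace $Y$ of $\X$ contains a small RIS $(u_k)_k$ for which there is an escaping sequence $(b_k)_k$ with $b_k(u_k)=1/20$ for all $k$.
\end{prp}

\begin{proof}
We use the blocking argument of James \cite{J}. Take a normalized block sequence $(x_k)_k$ with $\sum_k\dist(x_k,Y)<\infty$. By Lemma \ref{escape} we may assume that it satisfies \eqref{lowerest}. Fix $N\geqslant2$ and $k_0$. Let $\phi(j)$ be the supremum of the norms of signed sums of at most $N^j$ distinct terms $x_k$ with $k\geqslant k_0$.

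Suppose that $\phi(j+1)\leqslant\frac N2\phi(j)$ for all $j\geqslant 0$, so that $\phi(j)\leqslant(N/2)^j$. For odd $p$, let $j$ be least with $N^j\geqslant n_p$. Then
\[
\frac{c\,n_p}{24\,m_p}\leqslant Nn_p2^{-j}\leqslant Nn_p^{1-1/\log_2N},
\]
which is false for large $p$ by \eqref{parameters}. So for some $j$ there is a signed sum of at most $N^{j+1}$ terms whose norm exceeds $\frac N2\phi(j)$. Dividing it by $N\phi(j)$ gives a vector $u$ as in Lemma \ref{average}, with $\frac12<\|u\|\leqslant1$ and $\dist(u,Y)\leqslant\sum_{k\geqslant k_0}\dist(x_k,Y)$.

Let $N$ and $k_0$ tend to infinity and perturb. We obtain a coordinatewise null sequence $(u_k)_k$ in $Y$ with $\|u_k\|>1/4$, $\limsup_k\|u_k\|\leqslant1$ and $\limsup_km_w|u_k|_w\leqslant4$ for all $w$. Choose $b_k\in\pm W$ with $b_k(u_k)>1/4$. Each finite weight and each simple frame can occur only finitely often among the $b_k$, so $(b_k)_k$ is escaping. Finally, divide $u_k$ by $20b_k(u_k)$, which exceeds $5$.
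\end{proof}

\subsection{Exact vectors}
Since the weight of a non-simple frame is its start, the following lemma can replace the usual basic inequality.

\begin{lem}\label{descent}
Let $p\geqslant0$ and $M\geqslant0$, and let $E:W\to\R$ satisfy the following.
\begin{itemize}
\item[(a)] $E(g)=0$ if the end of $g$ is at most $p$.
\item[(b)] $|E(g)|\leqslant M$ if $g$ has weight $p$, and $|E(g)|\leqslant M/n_{p-1}$ if $g$ has weight greater than $p$.
\item[(c)] If $g$ has weight $w<p$ then, in the notation of \eqref{unfold}, $E(g)=\frac1{m_w}\sum_s(E(h_s)+E(b_s))$. Here $E$ is extended to inputs by homogeneity.
\end{itemize}
Then $|E(g)|\leqslant M$ for all $g\in W$, and $|E(g)|\leqslant4M/m_w$ if $g$ has weight $w<p$.
\end{lem}

\begin{proof}
We use induction on the end of $g$. Let $g$ have weight $w<p$. Among the children that end after $p$, all but at most one start after $p$ and hence have weight greater than $p$. Thus
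\[
|E(g)|\leqslant\frac2{m_w}\Big(M+n_w\frac M{n_{p-1}}\Big)\leqslant\frac{4M}{m_w}\leqslant M.\qedhere
\]
\end{proof}

\begin{dfn}
A vector $y\in c_{00}$ supported in $(p,\infty)$ is \emph{$p$-exact} if $|y|_p\leqslant1$ and $|g(y)|\leqslant2m_p/n_p$ for all $g\in W$ of weight greater than $p$.

Successive vectors $u_1,\dots,u_{n_p}$ in $c_{00}$, supported in $(p,\infty)$ and of norm at most one, form a \emph{$p$-RIS} if $|u_1|_w\leqslant1/m_w$ for $w\leqslant p$ and, for $l>1$, $|u_l|_w\leqslant1/m_w$ for $w\leqslant\max\bigcup_{r<l}\supp u_r$ and for $w\leqslant p$.
\end{dfn}

Lemma \ref{descent}, applied to $E(g)=g(y)$, shows that a $p$-exact vector satisfies
\begin{equation}\label{exact}
\|y\|\leqslant1\qquad\text{and}\qquad|y|_w\leqslant4/m_w\quad\text{for }w<p.
\end{equation}

\begin{lem}\label{upper}
If $(u_l)_{l=1}^{n_p}$ is a $p$-RIS, then $\frac{m_p}{n_p}\sum_l\ep_lu_l$ is $p$-exact for every choice of signs.
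\end{lem}

\begin{proof}
The bound for weight $p$ is immediate, and a simple functional acts on at most one $u_l$. Let $g$ have finite weight $w>p$. It vanishes on all terms before the first one whose support meets $(w,\infty)$. On that term it has modulus at most $1$, and on each later term at most $1/m_w$. Hence $\sum_l|g(u_l)|\leqslant1+n_p/m_w\leqslant2$.
\end{proof}

Let $P$ be a free frame with start $p$ and children $P_1,\dots,P_n$. We call $v_1,\dots,v_n\in c_{00}$ \emph{aligned} with $P$ if they are supported in $(p,\infty)$ and $v_l$ vanishes on the interval of $P_r$ whenever $r\neq l$.

\begin{rmk}\label{hump}
Let $(u_k)_k$ be a small RIS. For every $q$, all sufficiently late terms are as close as we wish to vectors $u\in c_{00}$ supported in $(q,\infty)$ with $\|u\|\leqslant1$ and $|u|_w\leqslant1/m_w$ for $w\leqslant q$. So we may choose, one term at a time, a $p$-RIS whose terms approximate terms of one or several given small RIS.

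Suppose that $p$ is odd and that each RIS is accompanied by an escaping sequence. By choosing late enough terms, we can also arrange that the frames of the corresponding functionals are the children of a free frame with start $p$, and that the $p$-RIS is aligned with this frame.
\end{rmk}

\begin{prp}\label{shrinking}
The basis of $\X$ is shrinking. In particular, every RIS is weakly null.
\end{prp}

\begin{proof}
Otherwise there are a normalized block sequence $(x_k)_k$, a functional $x^*$ of norm one and $c>0$ with $x^*(x_k)\geqslant c$ for all $k$. By Lemma \ref{average}, successive averages of $(x_k/5)_k$ of increasing lengths form a small RIS, and $x^*$ is at least $c/5$ on its terms. Remark \ref{hump} and Lemma \ref{upper} give, for every $p$, a $p$-exact vector $y$ with $x^*(y)\geqslant cm_p/6$. For large $p$ this contradicts \eqref{exact}.
\end{proof}

\section{Dependent sequences}

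We now relate traces to the actual values of functionals. We first show how to find vectors on which the correctors almost vanish. We then prove that, on suitable sums of such vectors, every functional agrees with its trace up to a small error.

\begin{lem}\label{random}
Let $P$ be a free frame with start $p$ and $n=n_p$ children $P_l$, and let $b_l\in\pm D_{P_l}$. Let $v_1,\dots,v_n$ be aligned with $P$ and of norm at most one. Put
\[
v^\ep=\frac{m_p}{n_p}\sum_{l=1}^n\ep_lv_l,\qquad\bar v=\frac1{24n}\sum_{l=1}^nb_l(v_l).
\]
Let $\ep$ be uniformly distributed in $\{-1,1\}^n$ and fix $g\in D_P$. Then each of the events
\[
|f^\ep(v^\ep)-\bar v|>1/m_p,\qquad|g(v^\ep)|>1/m_p
\]
has probability at most $4m_p^{-4}$.
\end{lem}

\begin{proof}
By \eqref{feps}, $f^\ep(v^\ep)-\bar v=\frac1n\sum_l\ep_lh^\ep_l(v_l)$. Since $h_l^\ep$ depends only on $\ep_1,\dots,\ep_{l-1}$, the summands are orthogonal, and they are bounded by $1$. By \eqref{unfold}, $g(v^\ep)=\frac1n\sum_l\ep_lc_l$ for constants $c_l$ with $|c_l|\leqslant2$. Both second moments are therefore at most $4/n_p\leqslant4m_p^{-6}$, and Chebyshev's inequality applies.
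\end{proof}

\begin{dfn}\label{dependent}
Let $t$ be a junction, let $t=\tau_0\prec\tau_1\prec\cdots\prec\tau_{n_t}=t^+$ be consecutive nodes, and let $\alpha:\Lambda_t\to\R$. Put $i_s=\tau_{s-1}+1$. A sequence $(y_s)_{s=1}^{n_t}$ is \emph{adapted} to this path, with values $\alpha$, if each $y_s$ is supported in $(i_s,\tau_s]$ and
\[
|h_{P^{\tau_s},F}(y_s)|\leqslant\frac1{m_t}\quad(F\in\F_{i_s}),\qquad
|f^{\tau_s}_V(y_s)-\alpha(V)|\leqslant\frac1{m_t}\quad(V\in\Lambda_t).
\]
It is \emph{dependent} if, in addition, each $y_s$ is $i_s$-exact. In either case its \emph{normalized sum} is
\[
x=\frac{m_t}{\theta_tn_t}\sum_{s=1}^{n_t}y_s.
\]
\end{dfn}

Set $\eta_t=8/(\theta_tm_t)$. By \eqref{parameters},
\begin{equation}\label{errors}
480\sum_{t\geqslant0}\#\Lambda_t\,\eta_t\leqslant2^{-20}.
\end{equation}

\begin{prp}\label{main}
Let $x$ be the normalized sum of a sequence as in Definition \ref{dependent}.
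\begin{itemize}
\item[(i)] If the sequence is adapted, then $\|x\|\geqslant|\alpha(V)|-\eta_t$ for all $V\in\Lambda_t$.
\item[(ii)] If the sequence is dependent, then for every $g\in W$
\[
\Big|g(x)-\sum_{V\in\Lambda_t}\alpha(V)\,\langle\hat g(t^+),d_{t,V}\rangle\Big|\leqslant\eta_t.
\]
\end{itemize}
\end{prp}

\begin{proof}
Let $y=\sum_sy_s$. Consider a functional $g$ of weight $t$. Since $t$ is even, $g=h_{Q,F}$ for a coded frame $Q$, with path $t=\tau'_0\prec\cdots\prec\tau'_a$, say. Put $V=F(t)$ and let $k$ be the largest index with $\tau'_k=\tau_k$. Expand $g$ by \eqref{unfold}. For $s\leqslant k$ the term $h_s+b_s=h_s+\theta_tf^{\tau_s}_V$ acts only on $y_s$, so that
\begin{equation}\label{common}
|(h_s+b_s)(y)-\theta_t\alpha(V)|\leqslant2/m_t .
\end{equation}
Taking for $Q$ the coded frame of $t^+$, and $F$ constant, gives $|g(x)-\alpha(V)|\leqslant2/(\theta_tm_t)$. This proves (i).

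For (ii), let $E(g)$ be the expression inside the absolute value. We check the assumptions of Lemma \ref{descent} with $p=t$ and $M=\eta_t$. If the end of $g$ is at most $t$, both terms of $E(g)$ vanish, so (a) holds. Condition (c) follows from \eqref{unfold}, because $\langle d^*_{w,V'},d_{t,V}\rangle=0$ for $w<t$. It remains to verify (b).

{\em Case 1: $g$ has weight $w>t$.} Then $g$ is simple or starts after $t$, so $E(g)=g(x)$. If $w\neq i_s$, then exactness, \eqref{exact} and \eqref{parameters} give $|g(y_s)|\leqslant n_t^{-2}$. Indeed, the bound is $4/m_w$ when $w<i_s$, and $2m_{i_s}/n_{i_s}$ when $w>i_s$. Consequently
\begin{equation}\label{high}
|g(y)|\leqslant2,\qquad\text{and}\qquad|g(y)|\leqslant1/n_t\ \text{ if }w\notin\{i_1,\dots,i_{n_t}\}.
\end{equation}
Hence $|E(g)|\leqslant2m_t/(\theta_tn_t)\leqslant\eta_t/n_{t-1}$.

{\em Case 2: $g$ has weight $t$.} We use the notation from the beginning of the proof. The children of $Q$ start after $t$. So by \eqref{unfold} the coefficient $\langle\hat g(t^+),d_{t,V'}\rangle$ is $k/n_t$ for $V'=V$, and zero otherwise.

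For $s\leqslant k$ we have \eqref{common}. The term with $s=k+1$, if there is one, satisfies $|(h_s+b_s)(y)|\leqslant4$ by \eqref{high}. For $s>k+1$ the node $\tau'_{s-1}$ is not on the path from $t$ to $t^+$. The weight $\tau'_{s-1}+1$ of the $s$-th child therefore differs from every $i_r$, and \eqref{high} gives $|(h_s+b_s)(y)|\leqslant2/n_t$. Adding up,
\[
|E(g)|\leqslant\frac1{\theta_tn_t}\Big(\frac{2k}{m_t}+4+2\Big)\leqslant\eta_t.\qedhere
\]
\end{proof}

\section{The space $\X$ is $\Li$-saturated}

In this section we construct, close to any given subspace, a copy of the Bourgain-Delbaen structure carried by a branch of $\T$. Put $\delta=2^{-20}$.

\begin{prp}\label{branch}
Let $Y$ be a subspace of $\X$. There are an infinite branch of $\T$, with junctions $0=t_0\prec t_1\prec\cdots$, and vectors $x_{t_i,V}$, $V\in\Lambda_{t_i}$, supported in $(t_i,t_{i+1}]$, such that $\dist(x_{t_i,V},Y)<\eta_{t_i}$ and
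\begin{equation}\label{prediction}
\big|g(x_{t_i,V})-\langle\hat g(t_{i+1}),d_{t_i,V}\rangle\big|\leqslant480\,\eta_{t_i}\qquad\text{for all }g\in W.
\end{equation}
\end{prp}

\begin{proof}
Take the sequences given by Proposition \ref{RIS}. Suppose that the branch has been chosen up to a node $\sigma$. Let $t$ be the last junction with $t\preceq\sigma$, and put $p=\sigma+1$. By Remark \ref{hump} there are a free frame $P$ with start $p$ and $n_p$ children $P_l$, functionals $b_l\in\pm D_{P_l}$, and a $p$-RIS $(v_l)_l$ aligned with $P$, such that $|b_l(v_l)-1/20|\leqslant1/m_p$ and each $v_l$ is as close to $Y$ as we wish.

Choose independent uniform sign vectors $\ep(V)$, $V\in\Lambda_t$, and put $f_V=f^{\ep(V)}$ and $y_V=v^{\ep(V)}$. For $V'\neq V$ the functional $f_{V'}$ is independent of $y_V$. By Lemma \ref{random}, each of the inequalities
\[
\Big|f_V(y_V)-\frac1{480}\Big|\leqslant\frac2{m_p},\qquad|f_{V'}(y_V)|\leqslant\frac1{m_p},\qquad|h_{P,F}(y_V)|\leqslant\frac1{m_p},
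\]
where $V\neq V'$ are in $\Lambda_t$ and $F\in\F_p$, fails with probability at most $4m_p^{-4}$. There are at most $2(\#\F_p)^2\leqslant2m_p^2$ of them, so we can fix signs for which all of them hold. By Lemma \ref{upper} each $y_V$ is $p$-exact. The move $(\sigma,P,(f_V)_V)$ is attached to infinitely many nodes. We continue the branch with one of them that lies beyond the supports of all the $y_V$.

Note that $2/m_p\leqslant1/m_t$. So the $n_t$ steps that follow a junction $t$ produce, for each $V\in\Lambda_t$, a dependent sequence with values $\frac1{480}\one_{\{V\}}$. Let $x_{t,V}$ be $480$ times its normalized sum. Proposition \ref{main}(ii) gives \eqref{prediction}. The estimate for the distance holds provided that the vectors $v_l$ were chosen close enough to $Y$.
\end{proof}

\begin{thm}\label{saturated}
Every subspace $Y$ of $\X$ contains an $\mathscr{L}_{\infty,2000}$-subspace.
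\end{thm}

\begin{proof}
Take the branch and the vectors of Proposition \ref{branch}, and put $\Gamma_k=\{(t_i,V):i<k,\ V\in\Lambda_{t_i}\}$. Fix $k\geqslant1$. For scalars $(a_\gamma)_{\gamma\in\Gamma_k}$ define
\[
z=\sum_{\gamma\in\Gamma_k}a_\gamma x_\gamma,\qquad
a=\sum_{\gamma\in\Gamma_k}a_\gamma d_\gamma,\qquad
|a|=\max_{\gamma\in\Gamma_k}|\langle e^*_\gamma,a\rangle|,\qquad
\mu=\max_{\gamma\in\Gamma_k}|a_\gamma|.
\]
The families $(e^*_\gamma)_{\gamma\in\Gamma_k}$ and $(d^*_\gamma)_{\gamma\in\Gamma_k}$ are bases of the same space, so $|\cdot|$ is a norm isometric to that of $\ell_\infty(\Gamma_k)$. We claim that
\begin{equation}\label{equivalence}
|a|/72\leqslant\|z\|\leqslant25|a|.
\end{equation}

For $i\leqslant k$ let $z_i$ be the part of the sum defining $z$ that is indexed by $\Gamma_i$. It is the restriction of $z$ to $[1,t_i]$, so $\|z_i\|\leqslant2\|z\|$. For every $g\in W$ the vector $\hat g(t_i)$ is a combination of the $d^*_\gamma$ with $\gamma\in\Gamma_i$. For $j<i$, its coefficient at $d^*_{t_j,V}$ equals that of $\hat g(t_{j+1})$. By \eqref{prediction} and \eqref{errors},
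\begin{equation}\label{approx}
|g(z_i)-\langle\hat g(t_i),a\rangle|\leqslant\delta\mu .
\end{equation}
Proposition \ref{trace} gives $\mu\leqslant11|a|$ and $|\langle\hat g(t_k),a\rangle|\leqslant24|a|$. Thus \eqref{approx} with $i=k$ proves the upper estimate in \eqref{equivalence}.

For the lower estimate fix $\gamma=(t_i,V)\in\Gamma_k$. Let $Q$ be the coded frame of $t_{i+1}$, and let $g$ be its corrector with constant rule $V$. The traces of the children of $Q$ only change at nodes $\sigma$ with $t_i<t(\sigma)<t_{i+1}$, and there are no such nodes on our branch. Hence $\hat g(t_k)=d^*_\gamma$ by \eqref{unfold}. Now \eqref{approx} gives $|a_\gamma|\leqslant\|z\|+\delta\mu$. Since $\gamma$ was arbitrary,
\begin{equation}\label{coefficients}
\mu\leqslant2\|z\|.
\end{equation}

If $V\neq\mathbf 0$, then $V$ is a functional in $W$, with frame $P$ and rule $F$, say, and $R_V(t_i)=\hat V(t_i)-O(\omega_P,F)(t_i)$. By \eqref{approx} and \eqref{coefficients}, $|\langle\hat V(t_i),a\rangle|\leqslant3\|z\|$. Also $|\langle O(\omega_P,F)(t_i),a\rangle|\leqslant\omega_P(t_i)\mu\leqslant4\|z\|$. So for every $V$, \eqref{dstar} yields
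\[
|\langle e^*_\gamma,a\rangle|\leqslant|a_\gamma|+10|\langle R_V(t_i),a\rangle|\leqslant72\|z\|.
\]
This proves \eqref{equivalence}.

Choose $\tilde x_\gamma\in Y$ with $\sum_\gamma\|x_\gamma-\tilde x_\gamma\|\leqslant\delta$, which is possible by \eqref{errors}. By \eqref{coefficients}, replacing each $x_\gamma$ by $\tilde x_\gamma$ moves $z$ by at most $2\delta\|z\|$. The spaces spanned by $(\tilde x_\gamma)_{\gamma\in\Gamma_k}$ therefore increase with $k$ and are $1801$-isomorphic to $\ell_\infty(\Gamma_k)$. The closure of their union is a subspace of $Y$, and it is an $\mathscr{L}_{\infty,\lambda}$-space for every $\lambda>1801$.
\end{proof}

\section{Operators on the subspaces of $\X$}

We first show that an operator defined on a subspace of $\X$ acts as a scalar on rapidly increasing sequences. We then prove that these sequences detect compactness whenever the dual of the domain has the Schur property.

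\begin{prp}\label{scalar}
Let $Y$ be a subspace of $\X$ and let $T:Y\to\X$ be an operator. There is $\lambda\in\R$ such that $\|Tu_k-\lambda u_k\|\to0$ for every RIS $(u_k)_k$ in $Y$.
\end{prp}

\begin{proof}
Let $K\subset\R^2$ be the set of all pairs $(\lim_kb_k(u_k),\lim_kb_k(Tu_k))$, where $(u_k)_k$ is a RIS in $Y$, $(b_k)_k$ is escaping, and both limits exist. This set is closed under multiplication by scalars. By Proposition \ref{RIS} it contains a point with non-zero first coordinate.

We claim that $K$ lies on a line through the origin. If not, suitable multiples of two independent points of $K$ have sum $(0,48c)$ with $c>0$. After scaling, we may assume that both corresponding RIS are small and satisfy $\limsup_k\|Tu_k\|<1$. By Proposition \ref{shrinking} their images under $T$ are weakly null.

Fix a junction $t$. We build a path of $n_t$ steps above it. Given the current node $\sigma$, put $p=\sigma+1$ and apply Remark \ref{hump}, taking terms alternately from the two RIS. This yields a free frame $P$ with start $p$, functionals $b_l$, and a $p$-RIS $(v_l)_{l=1}^{n_p}$ aligned with $P$, whose terms approximate vectors $\tilde v_l\in Y$. At the same time we choose vectors $w_l$ of norm at most one, aligned with $P$, that approximate the $T\tilde v_l$. All approximations can be made as close as we wish. Since $n_p$ is even, we may assume, in the notation of Lemma \ref{random}, that $|\bar v|\leqslant1/m_p$ and $|\bar w-c|\leqslant1/m_p$. That lemma then provides $\ep$ such that
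\[
|f^\ep(v^\ep)|\leqslant\frac2{m_p},\qquad|f^\ep(w^\ep)-c|\leqslant\frac2{m_p},\qquad
|h_{P,F}(v^\ep)|,\ |h_{P,F}(w^\ep)|\leqslant\frac1{m_p}
\]
for all $F\in\F_p$. Put $f_V=f^\ep$ for every $V\in\Lambda_t$. We continue the path with a node that has the move $(\sigma,P,(f_V)_V)$ attached to it and lies beyond the supports of $v^\ep$ and $w^\ep$.

After $n_t$ steps, the vectors $v^\ep$ form a dependent sequence with constant value $0$, and the vectors $w^\ep$ form an adapted sequence with constant value $c$. Let $x$ and $x'$ be their normalized sums. By Proposition \ref{main}, $\|x\|\leqslant\eta_t$ and $\|x'\|\geqslant c-\eta_t$. If the approximations were close enough, there is $\tilde x\in Y$ with $\|x-\tilde x\|\leqslant\eta_t$ and $\|x'-T\tilde x\|\leqslant\eta_t$. Hence
\[
c-2\eta_t\leqslant2\eta_t\|T\|.
\]
There are arbitrarily large junctions by Proposition \ref{branch}, and $\eta_t\to0$. This contradiction proves the claim.

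Thus $K\subset\{(r,\lambda r):r\in\R\}$ for some $\lambda$. Suppose that $(Tu_k-\lambda u_k)_k$ is not norm-null for some RIS in $Y$. This sequence is weakly null, so after passing to a subsequence Lemma \ref{escape} gives an escaping $(b_k)_k$ with $\inf_kb_k(Tu_k-\lambda u_k)>0$. A further subsequence produces a point of $K$ off the line, which is impossible.
\end{proof}

\begin{prp}\label{compact}
Let $Y$ be a subspace of $\X$ whose dual has the Schur property. If $S:Y\to\X$ maps every RIS in $Y$ to a norm-null sequence, then $S$ is compact.
\end{prp}

\begin{proof}
Suppose that $S$ is not compact. Since $Y^*$ is separable, $S$ maps some weakly null sequence to a seminormalized one. By Lemma \ref{escape} there is an escaping sequence $(b_k)_k$ with $\inf_k\|S^*b_k\|>0$. The sequence $(S^*b_k)_k$ is weak$^*$ null. It has no weakly Cauchy subsequence, since by the Schur property such a subsequence would converge in norm, necessarily to zero. By Rosenthal's $\ell_1$ theorem \cite{R} we may assume that, for some $c>0$,
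\[
\Big\|\sum_ka_kS^*b_k\Big\|\geqslant4c\sum_k|a_k|\qquad\text{for all }(a_k)_k\in c_{00}.
\]
We may also assume that each $b_k$ ends before the next one starts.

Fix $N$, and an odd $p$ with $Nm_p/20\leqslant n_p$. Take successive sets $H_j\subset\N$ of cardinality $m_p/20$, and let $\bar b_j$ be the average of the $b_k$ with $k\in H_j$. Then $(\bar b_j)_j$ is weak$^*$ null, and there are $v_j$ in the unit ball of $Y$ with $\bar b_j(Sv_j)>3c$. After passing to a subsequence, $(v_j)_j$ is weakly Cauchy and $|\bar b_j(Sv_{j-1})|<c$ for $j>1$. The vectors $z_j=(v_j-v_{j-1})/2$ lie in the unit ball of $Y$, tend weakly to zero, and satisfy $\bar b_j(Sz_j)>c$.

Let $0<\xi<1/N$. By a gliding hump argument choose $j_1<\cdots<j_N$ and vectors $z'_r,w_r\in c_{00}$ within $\xi$ of $z_{j_r}$ and $Sz_{j_r}$ respectively, with the following properties.
\begin{itemize}
\item The $z'_r$ are successive, supported in $(N,\infty)$, and of norm at most one.
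\item All $b_k$ with $k\in H_{j_1}\cup\cdots\cup H_{j_N}$ start after $p$.
\item The vector $w_r$ vanishes on the interval of the frame of $b_k$ whenever $k\in H_{j_s}$ and $s\neq r$.
\end{itemize}
The frames of these $b_k$ are the children of a free frame with start $p$, whose groups correspond exactly to the sets $H_{j_r}$. Lemma \ref{lower} gives signs $\delta_r$ with
\[
\Big\|\sum_{r=1}^N\delta_rw_r\Big\|\geqslant\frac1{480}\sum_{r=1}^N\bar b_{j_r}(w_r)\geqslant\frac{N(c-\xi)}{480}.
\]
If $\xi$ is small enough, the vector $u_N=\frac1N\sum_r\delta_rz_{j_r}\in Y$ satisfies $\|Su_N\|\geqslant c/500$. On the other hand, $u_N$ is within $1/N$ of $\frac1N\sum_r\delta_rz'_r$. By Lemma \ref{average}, $(u_N)_N$ is a RIS, contrary to the assumption on $S$.
\end{proof}

\begin{proof}[Proof of the Theorem]
The basis is shrinking by Proposition \ref{shrinking}, and (i) is Theorem \ref{saturated}.

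Given $T:Y\to\X$, take $\lambda$ from Proposition \ref{scalar} and put $S=T-\lambda I_Y$. By Proposition \ref{RIS} every subspace of $Y$ contains a seminormalized RIS, so $S$ is strictly singular. If a subspace of $\X$ were the direct sum of two subspaces, the associated projection would not be of this form. Hence $\X$ is HI, and (ii) is proved.

Every subspace $Y$ of $\X$ has separable dual and thus does not contain $\ell_1$. For such a space the Dunford-Pettis property is equivalent to the Schur property of $Y^*$ (see \cite{D}). This covers $\Li$-subspaces, since an $\Li$-space with separable dual has dual isomorphic to $\ell_1$ \cite{LS}. Now (iii) follows from Proposition \ref{compact}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $\mathfrak{Z}$ be an $\Li$-subspace of $\X$. It is $\Li$-saturated by (i) and HI by (ii), so it contains neither $c_0$ nor $\ell_1$. By (iii) and \cite{LS}, all of its $\Li$-subspaces, including $\mathfrak{Z}$ itself, have the scalar-plus-compact property and dual isomorphic to $\ell_1$. In particular no subspace of $\mathfrak{Z}$ is reflexive. Finally, a space with a boundedly complete basis and separable dual has a reflexive subspace \cite{JR}, so $\mathfrak{Z}$ contains no boundedly complete basic sequence.
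\end{proof}

\begin{rmk}\label{sharp}
Some hypothesis on $Y$ is needed in (iii). Indeed, every subspace of $\X$ has a further subspace that fails the scalar-plus-compact property. By a theorem of \cite{AOST}, this happens in any space containing a normalized weakly null sequence whose spreading model is not equivalent to the basis of $\ell_1$ and has $1$ in its Krivine set. The last condition means that, for every $N$, the basis of $\ell_1^N$ is almost isometrically represented by identically distributed blocks of the spreading model.

Normalize the RIS of Proposition \ref{RIS} and pass to a subsequence with a spreading model $(\tilde u_i)_i$. This spreading model is $1$-suppression unconditional. Put $\phi(n)=\|\tilde u_1+\cdots+\tilde u_n\|$. By \eqref{lowerest}, Lemma \ref{upper} and \eqref{exact}, $\phi(n_p)$ is comparable to $n_p/m_p$ for odd $p$. The upper bound shows that $(\tilde u_i)_i$ is not equivalent to the basis of $\ell_1$. The lower bound and \eqref{parameters} give $\sup_n\phi(Nn)/\phi(n)=N$ for every $N$. Hence there are $N$ identically distributed normalized blocks that are $3$-equivalent to the basis of $\ell_1^N$. James' argument \cite{J} preserves identical distribution and improves the constant $3$ to any number greater than $1$.
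\end{rmk}

\end{document}
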